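\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\mz}{\mathbb Z}
\newcommand{\mq}{\mathbb Q}
\newcommand{\mc}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\thalf}{\tfrac12}
\newcommand{\ov}{\overline}
\newcommand{\lle}{\preccurlyeq}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{mytheo}{Theorem}[section]
\newtheorem{myprop}[mytheo]{Proposition}
\newtheorem{mylemma}[mytheo]{Lemma}
\newtheorem{myremark}[mytheo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Analytic ranks over cyclotomic fields]{Analytic ranks of elliptic curves over all cyclotomic fields of squarefree conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an elliptic curve over $\mq$ has analytic rank $o(\phi(q))$ over $\mq(e^{2\pi i/q})$, as $q\to\infty$ through all squarefree integers. More generally, for any newform of even weight, 100\% of the primitive twists modulo $q$ have non-zero central value. The work of Chinta and his successors needs characters whose order is a large power of $q$, and these need not exist when $q$ is composite.
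\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}

Fix an elliptic curve $E/\mq$ and write $K_q=\mq(e^{2\pi i/q})$. With the central point normalized to be $\frac12$, we have
\[
\text{analytic rank of }E(K_q)=\sum_{\chi\bmod q}\ \underset{s=\frac12}{\mathrm{ord}}\ L(E\otimes\chi,s)\ll\phi(q)\log q .
\]
One expects the rank to be negligible in comparison with the degree $\phi(q)$. For prime $q$ this is a theorem of Chinta \cite{Ch}, who obtained the bound $q^{7/8+\varepsilon}$. The exponent was lowered to $\frac{45}{52}$ by Dasgupta and Khan \cite{DK}, and to $\frac7{10}$ by Shekhar, Singh and Singh \cite{SSS}. For general $q$, Pa\c sol and \c Turca\c s \cite[Theorem 5]{PT} proved non-vanishing for every primitive character of order greater than $q^{3/4+\varepsilon}$.

All of these results concern characters of large order, and a composite modulus may have none. If $q=p(2p-1)$ with both factors prime, every order is less than $2\sqrt q$. There are even infinitely many squarefree $q$ for which every order is at most $(\log q)^{O(\log\log\log q)}$; see \cite{EPS}. For such moduli the results above give nothing. Our main theorem puts no condition on the group $(\mz/q\mz)^*$.

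\begin{mytheo}\label{thm:curves}
For every elliptic curve $E/\mq$, as $q\to\infty$ through the squarefree integers,
\[
\text{analytic rank of }E(K_q)=o(\phi(q)).
\]
\end{mytheo}

By modularity \cite{BCDT}, this will be deduced from a statement about newforms.

\begin{mytheo}\label{thm:forms}
Let $f$ be a holomorphic newform of even weight, level $N$ and any nebentypus. As $q\to\infty$ through the odd squarefree integers prime to $N$, the proportion of primitive characters $\chi\bmod q$ with $L(f\otimes\chi,\thalf)=0$ tends to $0$.
\end{mytheo}

The proof gives no rate of convergence. In particular it does not improve the power savings known for prime $q$.

\subsection{Averaging over small Galois orbits}

By a theorem of Shimura, the characters with vanishing central value form a union of Galois orbits. Rohrlich \cite{Ro} exploited this by computing a first moment over one orbit, and Chinta added a mollifier. No such computation seems possible for an orbit of size $q^{o(1)}$. We instead treat almost all orbits at once, by showing that the pieces $F$ of the approximate functional equation have $F(\chi^a)$ and $F(\chi^b)$ uncorrelated for suitable bounded $a,b$. Averages of this shape are called toroidal in \cite{FKMS}. There are three main difficulties.

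The first is the dual sum. It leads to a bilinear form of length $q^{1-\delta}$ whose kernel is a hypergeometric sum, and we must beat the spectral bound. Proposition \ref{prop:bil} saves $q^{-c/\max(a,b)}$. We show that one large singular value forces many, and then bound a high trace. This use of multiplicity goes back to Sarnak and Xue \cite{SX}. Related methods for Kloosterman sums \cite{Shk,BP} rest on the group $\mathrm{SL}_2$. No such group is available here, and we bound the traces geometrically.

Secondly, if $a,b\le H$, this saving only pays for a mollifier of length $q^{c/H}$. We supplement it with a resonator, as in \cite{So}, which the dual sum absorbs at no cost. The variance is then too large to be overcome by $H$ orthogonal conjugates. However, it comes from the sparse and random-like set of characters where the resonator is large. Estimates for random submatrices, in the spirit of \cite{BT,Tr}, let us profit from all $H^2$ ratios $b/a$.

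Finally, the terms with $n$ near $q$ or $q^{1/2}$ escape our correlation estimates. We show that they are small in $L^1$, by a qualitative form of Harper's argument for better than square-root cancellation \cite{Ha1,Ha2}.

\section{The set-up}

Fix $f$ as in Theorem \ref{thm:forms}, of weight $2\kappa$. Let $\lambda(n)$ and $\mu_f(n)$ be the coefficients of $L(f,s)$ and $1/L(f,s)$. Let $q$ be odd, squarefree and prime to $N$. We write $\E$ for the average over the $\phi^*(q)$ primitive characters modulo $q$, and $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ for the associated inner product and norm.

All auxiliary parameters are fixed while $q\to\infty$, and all estimates are for large $q$. We write $A\lle B$ if $|A|\ll_\varepsilon q^\varepsilon B$ for every $\varepsilon>0$. This symbol and $o(1)$ may depend on all fixed parameters. Constants in $\ll$ depend only on $f$ unless we say otherwise. Note that $C^{\omega(q)}\lle1$ for fixed $C$. Arguments of characters are always positive rationals prime to $q$.

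\subsection{The Galois action}

Choose $N_0$ so that $K_{N_0}$ contains the maximal abelian subfield of the Hecke field of $f$. Let $\mathcal G=\{\sigma\in\widehat{\mz}^*:\sigma\equiv1\bmod N_0\}$. It acts by exponentiation on characters and on $(\mz/q\mz)^*$. The following is a consequence of \cite[Theorem 1]{Sh}.

\begin{myprop}\label{prop:Sh}
The set $Z$ of primitive $\chi\bmod q$ with $L(f\otimes\chi,\thalf)=0$ is stable under $\mathcal G$.
\end{myprop}

Put $F^\sigma(\chi)=F(\chi^\sigma)$, and let $\Pi$ be the orthogonal projection onto $\mathcal G$-invariant functions. Then $\|\Pi F\|$ is at most the norm of any average of conjugates $F^\sigma$.

Let $\Gamma\subset\mq^*$ be generated by the primes $\ell\equiv1\bmod N_0$. Let $\sigma_\ell\in\mathcal G$ have component $1$ at $\ell$ and component $\ell$ at every other prime, and define $\sigma_k$ for $k\in\Gamma$ by multiplicativity. We write $F^{(k)}$ and $x^{(k)}$ for the action of $\sigma_k$. If $k=b/a$ in lowest terms, let $\Delta_k$ be the largest divisor of $\phi(q)$ composed of primes dividing $ab$. For an integer $a\in\Gamma$, the homomorphism $x\mapsto x^{(a)}x^{-a}$ of $(\mz/q\mz)^*$ takes at most $\Delta_a$ values. The same holds for characters.

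\subsection{Dirichlet polynomials}

The \emph{height} of a reduced fraction is $h(n/m)=nm$. For $X\le q^{O(1)}$, $d\mid q$ and any $u$, we have
\begin{align}
\label{class}\#\{x:h(x)\le X,\ x\equiv u\bmod d\}&\lle1+X/d,\\
\label{ratio}\#\{(x,x'):h(x),h(x')\le X,\ x/x'=u\}&\lle Xh(u)^{-1/2}.
\end{align}
For \eqref{class}, divide into dyadic ranges and note that distinct congruent fractions with denominators $m,m'$ differ by at least $d/mm'$. For \eqref{ratio}, note that $h(x)h(x')=h(u)t^2$ for an integer $t$, and that each $t$ accounts for $\lle1$ pairs.

We call $F(\chi)=\sum_{h(x)\le X}c(x)\chi(x)$ a \emph{standard polynomial of height $\le X$} if $c(x)\lle h(x)^{-1/2}$. The proof of \eqref{ratio} shows that products of standard polynomials are standard. Orthogonality gives
\begin{equation}\label{orth}
\E\chi(x)=\frac1{\phi^*(q)}\sum_{\substack{d\mid q\\x\equiv1\bmod d}}\mu(q/d)\phi(d)\lle\sum_{\substack{d\mid q\\x\equiv1\bmod d}}\frac dq .
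\end{equation}
So if $F$ is standard of height $\le q^{2-\delta}$, then by \eqref{class}, uniformly in $u$,
\begin{equation}\label{tail}
\sum_{h(x)>Y}|c(x)\E\chi(ux)|\lle Y^{-1/2}+q^{-\delta/2}.
\end{equation}

In the \emph{random model}, the values $\chi(p)$ for $p\nmid q$ are independent and uniform on the unit circle. We write $\bE$ for its expectation and $[F]_r=(\bE|F|^r)^{1/r}$. Thus $\bE F=c(1)$.

Let $\delta>0$ be small. Given weights $W_i$, put
\[
A_i(s)=\sum_n\frac{\lambda(n)\chi(n)}{n^{1/2+s}}W_i\Big(\frac{\log n}{\log q}\Big),\qquad A_i=A_i(0).
\]
The root number is $w(\chi)=w_0\chi(N)\tau(\chi)^2/q$, where $|w_0|=1$ and $w_0$ does not depend on $\chi$.

\begin{mylemma}\label{lem:afe}
For $|s|\le(\log q)^{-1/2}$ we have
\[
L(f\otimes\chi,\thalf+s)=A_0(s)+A_1(s)+A_2(s)+w(\chi)\gamma(s)q^{-2s}\ov{A_3(-\bar s)}+O(q^{-1/4}),
\]
where $\gamma(s)\ll1$ and $\gamma(0)=1$. The weights $W_i$ do not depend on $\chi$, are supported in $[-1,2]$, and satisfy $W_i^{(j)}\ll_j\delta^{-j}$. Moreover:
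\begin{itemize}
\item $W_0=1$ on $[0,\frac1{10}]$, and $W_0(u)=0$ if $|u-\thalf|\le\delta$ or $u\ge1-\delta$;
\item $W_1$, $W_2$, $W_3$ are supported in $|u-\thalf|\le2\delta$, $|u-1|\le4\delta$, $u\le1-\delta$ respectively.
\end{itemize}
\end{mylemma}

\begin{proof}
Splitting the Mellin integral of $f\otimes\chi$ gives the usual approximate functional equation with weights $V_s(n/q^{1+t})$ and $V_{-s}(n/q^{1-t})$. Here $V_s(x)=\Gamma(\kappa+s,2\pi x/\sqrt N)/\Gamma(\kappa+s)$, which equals $1+O(x^{1/2})$ and decays exponentially. Average over $t\in[2\delta,3\delta]$ against a smooth density; this gives the derivative bounds. Cut off the negligible tails, replace the first weight by $1$ for $n\le q^{1/10}$ with a smooth transition below $q^{1/5}$, and apply a partition of unity.
\end{proof}

\begin{mylemma}\label{lem:mean}
Let $F$ be standard. If its height is $\le q^{2-\delta}$, then $\E F=\bE F+O(q^{-\delta/3})$. If its height is $\le q^{1/500}$, then $\E|A_2(s)|^2F=\bE|A_2(s)|^2F+O(q^{-1/20})$.
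\end{mylemma}

\begin{proof}
The first claim follows from \eqref{class} and \eqref{orth}, since $1\ne x\equiv1\bmod d$ forces $h(x)>d$. For the second we use \cite[Theorem 1]{Hc}. It implies that if $V$ is supported in $(0,X]^2$ and $x^iy^jV^{(i,j)}(x,y)\ll_{i,j}1$, then
\[
\sum_{am-bn=l}\lambda(m)\ov{\lambda(n)}V(am,bn)\ll X^{9/10+\varepsilon},
\]
uniformly in $a,b\ge1$ and $l\ne0$. The conditions $(mn,q)=1$ are removed by the identity $\lambda(n)1_{(n,q)=1}=\sum_{e\mid(n,q^2)}\mu_f(e)\lambda(n/e)$. Take $X=q^{1+4\delta+1/500}$. For each $d$ in \eqref{orth}, the off-diagonal terms contribute
\[
\lle q^{1/1000}\cdot\frac dq\cdot\frac Xd\cdot\frac{X^{9/10}}{q^{1-4\delta}}\le q^{-1/15}.\qedhere
\]
\end{proof}

\subsection{The mollifier and the resonator}

Let $0<\theta\le\theta_1\le\delta^2$, $y=q^\theta$ and $y_1=q^{\theta_1}$. By Rankin--Selberg theory,
\begin{equation}\label{RS}
\sum_{Y<p\le Y',\ p\nmid q}\frac{|\lambda(p)|^2}p=\log\frac{\log Y'}{\log Y}+O(1)\qquad(y\le Y\le Y').
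\end{equation}
Fix a smooth $\varphi$ supported in $[-1,1]$ and equal to $1$ on $[0,\thalf]$. Define
\begin{gather*}
M(s)=\sum_m\frac{\mu_f(m)\chi(m)}{m^{1/2+s}}\varphi\Big(\frac{\log m}{\log y}\Big),\qquad M=M(0),\\
z=\sum_{y<p\le y_1}\frac{\lambda(p)\chi(p)}{\sqrt p},\qquad
B_1=\sum_{\substack{m\le q^{\delta/2000}\\p\mid m\Rightarrow p>y_1}}\frac{\lambda(m)\chi(m)}{\sqrt m}.
\end{gather*}
In proving Theorem \ref{thm:forms} we may pass to subsequences of the moduli whenever we wish. So we may assume that $[z]_2^2\to v$, where $e^v\asymp\theta_1/\theta$. In the random model, the moments of $z$ then tend to those of a complex Gaussian of variance $v$. Put
\[
G=\sum_{j\le2v}\frac{z^j}{j!},\qquad B=GB_1,\qquad\cB=[B]_2^2 .
\]
We call $(\theta,\theta_1)$ \emph{admissible} if also $2v\theta_1\le\delta/2000$. Then $B$ has length at most $q^{\delta/1000}$. Let $P_{Y,Y'}(s)$ be the part of the Euler product of $L(f\otimes\chi,\thalf+s)$ with $Y<p\le Y'$.

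\begin{mylemma}\label{lem:model}
Let $r$ be even, $y\le Y\le q^2$ and $|\Re s|\le1/\log Y$. Then
\[
[P_{1,Y}(s)M]_r\ll_r(2+|s|\log y)^{O_r(1)}\Big(\frac{\log Y}{\log y}\Big)^{r/4}.
\]
Moreover
\[
[A_iM]_r\ll_{r,\delta}\theta^{-r/4},\quad[B_1]_r\ll_r\theta_1^{-r/4},\quad[A_3MB_1]_2^2\ll_\delta\theta^{-1}\theta_1^{-3},\quad\cB\asymp\delta/\theta .
\]
\end{mylemma}

\begin{proof}
By Fourier inversion, $M$ is an integral of $P_{1,y}(s')^{-1}$, with $s'=it/\log y$, against a rapidly decaying function of $t$. A prime $p\le y$ contributes $1+O_r(|p^{-s}-p^{-s'}|^2/p+p^{-3/2})$ to $\bE|P_{1,y}(s)/P_{1,y}(s')|^r$, and the product of these is $(2+|s-s'|\log y)^{O_r(1)}$. Also $[P_{y,Y}(s)]_r\ll_r(\log Y/\log y)^{r/4}$ by \eqref{RS}. This proves the first bound.

The second follows by writing $A_i$ as an integral of $P_{1,q^2}(it/\log q)$. Its constant depends linearly on a fixed $C^j$ norm of each of $W_i$ and $\varphi$. For the third, majorize the coefficients of $B_1$ by those of an Euler product. For the fourth, use
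\[
[P_{1,q^2}MB_1]_2\le[P_{1,y_1}M]_2[P_{y_1,q^2}]_4[B_1]_4 .
\]

Finally $[G]_2^2\to\sum_{j\le2v}v^j/j!\asymp e^v$, and $[B_1]_2^2\asymp\delta/\theta_1$. For the lower bound here, restrict to primes at most $q^{\delta/C}$ with $C$ large, and apply Markov's inequality to $\log m$ with the weights $|\lambda(m)|^2/m$.
\end{proof}

By Lemma \ref{lem:afe}, uniformly in $\chi$,
\begin{equation}\label{decomp}
\cB^{-1}L(f\otimes\chi,\thalf)M\ov B=S_1+S_2+S_3+o(1),
\end{equation}
where
\[
S_1=\cB^{-1}A_0M\ov B,\qquad S_2=\cB^{-1}w\,\ov{A_3B}\,M,\qquad S_3=\cB^{-1}(A_1+A_2)M\ov B .
\]

\section{Proof of Theorems \ref{thm:curves} and \ref{thm:forms}}

Passing to a subsequence, we may assume that for every prime $\ell$ the $\ell$-part of $\phi(q)$ is $q^{g_\ell+o(1)}$. Then $\sum_\ell g_\ell\le1$. The next three sections prove the following.

\begin{myprop}\label{prop:S1}
For every small $\delta$ and every admissible pair, $\|\Pi S_1-1\|=o(1)$.
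\end{myprop}

\begin{myprop}\label{prop:S2}
For every small $\delta$ and every $\eta>0$, there is an admissible pair with $\|\Pi S_2\|\le\eta+o(1)$.
\end{myprop}

\begin{myprop}\label{prop:S3}
For every $\eta>0$ and all sufficiently small $\delta$, we have $\E|S_3|\le\eta+o(1)$ for every admissible pair.
\end{myprop}

\begin{proof}[Proof of Theorem \ref{thm:forms}]
Given $\eta$, choose $\delta$ by Proposition \ref{prop:S3}, and then $(\theta,\theta_1)$ by Proposition \ref{prop:S2}. The left side of \eqref{decomp} vanishes on $Z$, and $\E1_ZS_i=\E1_Z\Pi S_i$ by Proposition \ref{prop:Sh}. Hence
\[
\E1_Z\le\|\Pi S_1-1\|+\|\Pi S_2\|+\E|S_3|+o(1)\le2\eta+o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Let $r(\chi)$ be the order of $L(f\otimes\chi,s)$ at $\thalf$. We first show that $\E\,r(\chi)^2\ll1$. Fix $\delta$ and $\theta$, and put $F(s)=L(f\otimes\chi,\thalf+s)M(s)$. Let $1\le T\le(\log q)^{1/3}$ and $s_0=T/\log q$. Absorbing the shifts into the weights, Lemmas \ref{lem:afe}--\ref{lem:model} give $\|F(s)\|\le e^{O(T)}$ for $|s|\le3s_0$. They also give
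\[
\|F(s_0)-1\|\ll e^{-\theta T/2}.
\]
Indeed $A_0M-1$, $A_1M$ and $A_2M$ are supported on $n>y^{1/2}$, where $n^{-s_0}\le e^{-\theta T/2}$, and the dual term has norm $\ll T^{O(1)}e^{-2T+T+\theta T}$.

So outside a proportion $O(e^{-\theta T})$ of characters, $|F(s_0)|\ge\thalf$ and the mean of $|F|$ on the circle $|s-s_0|=2s_0$ is at most $e^{O(T)}$. For these characters Jensen's formula gives $r(\chi)\ll T$. Since $r(\chi)\ll\log q$ always, $\E\,r(\chi)^2\ll1$. Cauchy's inequality and Theorem \ref{thm:forms} now give $\E\,r(\chi)=o(1)$.

Let $E$ have conductor $N$, and let $q$ be any squarefree integer. Each character modulo $q$ is induced by a product $\chi_0\chi_1$ of primitive characters, where the conductor of $\chi_0$ divides $N$ and the conductor $d$ of $\chi_1$ is prime to $N$. Apply the above to the finitely many newforms attached to the twists $E\otimes\chi_0$. Changing finitely many Euler factors does not affect the order at $\thalf$. The total is $\sum_{d\mid q}o_{d\to\infty}(\phi^*(d))=o(\phi(q))$.
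\end{proof}

\section{Proof of Proposition \ref{prop:S1}}

We need to know that $\sigma_k$ rarely takes a small rational to a small rational. In the next two lemmas, $k=b/a\in\Gamma$ is fixed, $k\ne1$, $d\mid q$ and $d\ge q^{1/2}$. The first uses the familiar device of taking products of solutions, as in \cite{SSS}.

\begin{mylemma}\label{lem:int}
Fix $0<\rho\le\frac1{10}$. Let $T=d^\beta$ with $\beta\le1-\rho$ and $|\beta-\thalf|\ge\rho$. For any unit $u$ and either sign, the number of integers $n,n'\le T$ with $n'\equiv u(n^{(k)})^{\pm1}\bmod d$ is $\lle\Delta_kT^{1-\rho}$.
\end{mylemma}

\begin{proof}
The solutions satisfy $n'^a\equiv u'n^{\pm b}$ for one of at most $\Delta_k$ units $u'$. Each such curve is parametrized by $(n,n')=(u_1t^a,u_2t^{\pm b})$. Completion and Weil's bound show that the count is $\lle\Delta_k(T^2/d+\sqrt d)$. This is $\lle\Delta_kTd^{-\rho}$ if $\thalf+\rho\le\beta\le1-\rho$.

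If $\beta\le\thalf-\rho$, we may assume $\beta\ge\varepsilon$. There is a bounded integer $j$ with $\thalf+\rho\le j\beta\le1-\rho$. Products of $j$ solutions are solutions for $T^j$ and $u^j$. By the divisor bound, the $j$th power of the count is $\lle\Delta_kT^jd^{-\rho}\le\Delta_kT^{j(1-\rho)}$.
\end{proof}

\begin{mylemma}\label{lem:rat}
There is an absolute $c>0$ such that for $X\le d^{1/5}$, the number of $x,x'$ of height at most $X$ with $x'\equiv x^{(k)}\bmod d$ is $\lle\Delta_kX^{1-c}$.
\end{mylemma}

\begin{proof}
We may assume that $X\ge q^\varepsilon$ and that there are at least $X^{1-c}$ solutions. Write $\lesssim$ for inequalities up to a factor $X^{O(c)}$. Since $X^4<d$, the solutions define a Freiman isomorphism $\psi:x\mapsto x'$. That is, $x_1x_2=x_3x_4$ if and only if $x_1'x_2'=x_3'x_4'$.

\emph{Claim.} Let $\psi$ be a Freiman isomorphism between sets of $\gtrsim X$ rationals of height at most $X$. Then there are $T\in[X^{1/2},2X]$, a sign, rationals $u,u'$, and $\gtrsim T$ integers $n\le T$ for which $\psi((un)^{\pm1})/u'$ has height $\lesssim T$. If $\psi$ takes integer values, these quotients are integers.

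After inverting the domain if necessary, it contains $\gtrsim X$ reduced fractions $n/m$ with $n\le T$ and $m\le T'$, where $TT'=2X$ and $T\ge X^{1/2}$. By Cauchy's inequality there is an $n_0$ such that for $\gtrsim TT'$ pairs $(n,m)$, both $n/m$ and $n_0/m$ are among these fractions. For such pairs put
\[
\alpha_n=\psi(n/m)/\psi(n_0/m),\qquad\beta_m=1/\psi(n_0/m).
\]
By the Freiman property, $\alpha_n$ does not depend on $m$. The $\beta_m$ are distinct, and $h(\alpha_n/\beta_m)\le X$.

Let $\mu$ be the rational whose valuation at each prime is the median of those of $1,\alpha_n,\beta_m$. Then
\[
h(\alpha_n/\mu)\,h(\mu/\beta_m)=h(\alpha_n/\beta_m)\le X.
\]
By the divisor bound, $\mu$ takes $\lesssim1$ values when either $n$ or $m$ is fixed. Fixing $n$, we see that the pairs with $h(\mu/\beta_m)\le Y$ number $\lesssim TY$. So at least half of the pairs have $h(\mu/\beta_m)\gtrsim T'$, and hence $h(\alpha_n/\mu)\lesssim T$. Now fix the most popular $m$, and then the most popular $\mu$, and take $u=1/m$, $u'=\mu/\beta_m$. If $\psi$ takes integer values, then $\beta_m$ has the least of the three valuations at each prime, so $\alpha_n/\mu$ is an integer. This proves the claim.

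Apply the claim to $\psi$, and then to the inverse of the resulting map, which takes integer values. We obtain $X^{1/4}\lesssim T\lesssim X$ such that a congruence as in Lemma \ref{lem:int} has $\gtrsim T$ solutions. Thus $T\lesssim\Delta_kT^{9/10}$, and $\Delta_k\ge X^c$ if $c$ is small. The lemma now follows from the trivial bound $\lle X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:S1}]
Let $m$ be in the support of $B$ and $n\le y^{1/2}$. The coefficient of $\chi(nm)$ in $A_0M$ is $\lambda(m)m^{-1/2}$ if $n=1$, and $0$ otherwise. For squarefree $m$ this is also the coefficient in $B$, and the other $m$ are negligible. Therefore $\bE S_1=1+o(1)$, and $F=S_1-\bE S_1$ is supported on heights between $y^{1/2}$ and $q^{1-\delta/2}$. Its denominators are at most $q^{\delta/1000}$, and its numerators avoid $[q^{1/2-\delta/2},q^{1/2+\delta/2}]$. By Lemmas \ref{lem:mean} and \ref{lem:model}, $\|F\|$ is bounded as $q\to\infty$.

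Expand $\langle F^{(k)},F\rangle$ by \eqref{orth}. A modulus $d$ and dyadic ranges $X\ge X'$ for the two heights contribute $\lle dq^{-1}\cN(XX')^{-1/2}$, where $\cN$ counts solutions of $x'\equiv x^{(k)}\bmod d$ in the support. By \eqref{class}, $\cN\lle X'(1+X/d)$. This disposes of $d<q^{1-\delta/10}$, and gives $\cN\lle X'$ for the other $d$.

For these $d$ we also have $\cN\lle\Delta_kX^{1-\delta/10}$. If $X\le q^{1/10}$, this is Lemma \ref{lem:rat}. Otherwise fix both denominators, in at most $q^{\delta/500}\le X^{\delta/50}$ ways, and apply Lemma \ref{lem:int} with $\rho=\delta/5$ to dyadic ranges of the larger numerator. Taking the geometric mean of the two bounds,
\[
\langle F^{(k)},F\rangle\lle\Delta_k^{1/2}y^{-\delta/40}+q^{-\delta/10}.
\]
For any $J$ there are primes $\ell_1,\dots,\ell_J\in\Gamma$ with $g_{\ell_i}<\theta\delta/100$. The $F^{(\ell_i)}$ are asymptotically orthogonal, so $\|\Pi F\|^2\le\|F\|^2/J+o(1)$.
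\end{proof}

\section{Proof of Proposition \ref{prop:S2}}

The following bound is proved in Section \ref{sec:bil}. Gauss sums are taken modulo $q$, whether or not the character is primitive.

\begin{myprop}\label{prop:bil}
For each $\delta>0$ there is $c(\delta)>0$ with the following property. Let $a,b$ be coprime positive integers with $b>2a$, let $\psi_1,\psi_2$ be characters modulo $q$, and let $u$ be a unit. Then
\[
\E\,\chi(u)\frac{\tau(\chi^b\psi_1)^2\,\ov{\tau(\chi^a\psi_2)}^2}{q^2}\sum_{m,n\le q^{1-\delta}}\alpha_m\beta_n\ov\chi(m)^b\chi(n)^a\ll_{a,b,\delta}q^{-c(\delta)/b}\|\alpha\|_2\|\beta\|_2 .
\]
\end{myprop}

Put $c_0=c(\delta/2)$. Suppose that $k=b/a\in\Gamma$ lies outside $[\thalf,2]$, and that $\sigma\in\mathcal G$ is such that $\chi^\sigma\ov\chi$ takes $\lle1$ values. Then
\begin{equation}\label{dual}
\langle(S_2^\sigma)^{(k)},S_2\rangle\lle\Delta_k\,y\,q^{-c_0/\max(a,b)}.
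\end{equation}
To see this, replace $\chi$ by $\chi^{\sigma_a}$. The homomorphism $\chi\mapsto(\chi^{\sigma\sigma_b}\chi^{-b},\chi^{\sigma_a}\chi^{-a})$ takes $\lle\Delta_k$ values $(\psi_1,\psi_2)$. The indicator of a fibre has the form $\sum_uc_u\chi(u)$ with $\sum|c_u|=1$. Expanding both copies of $M$ costs $\lle y$. Then apply Proposition \ref{prop:bil} to the coefficients of $A_3B$.

In the rest of this section, implied constants may depend on $\delta$. We distinguish two cases.

\subsection{The case where every $g_\ell$ is zero}

Here $\Delta_k\lle1$ for all $k$. We first show that different conjugates of short polynomials are independent.

\begin{mylemma}\label{lem:ind}
Let $k_1,\dots,k_t\in\Gamma$ be distinct, and let $F_1,\dots,F_t$ be standard. Suppose that $F_1$ has height $\le q^{2-\delta}$. Suppose that $F_2,\dots,F_t$ involve only primes exceeding $y$, and that the product of their heights is at most $Q_0$, where $y\le Q_0\le q^{\delta/2}$ and $Q_0^{t^4}\le q^{1/10}$. Then
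\[
\E\prod_iF_i^{(k_i)}=\prod_i\bE F_i+o(1).
\]
\end{mylemma}

\begin{proof}
For $d\mid q$, $d\ge q^{1/2}$, let $\cN$ count the solutions of $\prod x_i^{(k_i)}\equiv1\bmod d$ with $h(x_i)\le X_i$. Put $Q=\prod X_i$. We claim that for some $c_t>0$,
\begin{equation}\label{multi}
\cN\lle Q^{1/2-c_t}\qquad\text{if }Q^{t^4}\le d.
\end{equation}
For $t=2$, combine Lemma \ref{lem:rat} with $\cN\lle\min X_i$. For $t\ge3$, let $I$ index the $\lfloor t/3\rfloor$ smallest $X_i$, and let $Q_I\le Q^{1/3}$ be their product. By Cauchy's inequality $\cN^2\lle Q_I\cN_2$, where $\cN_2$ counts pairs of solutions that agree on $I$.

The quotients $u_i=x_i/x_i'$, $i\notin I$, of such a pair solve a congruence of the same kind in $t'\le4t/5$ variables, and $\prod h(u_i)\le Q^2$. As $2t'^4\le t^4$, induction applies. The pairs with $\prod h(u_i)\le Y$ number $\lle\cN Y$. By \eqref{ratio} and induction, the others number $\lle(Q/Q_I)Y^{-c_{t'}}$. So $\cN\lle Q^{1/3}Y+Q^{1/2}Y^{-c_{t'}/2}$, and $Y=Q^{1/12}$ gives \eqref{multi}.

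Now expand the product. By \eqref{tail} we may truncate $F_1$ at height $Q_0^2$. The moduli $d<q^{1/2}$ in \eqref{orth} are then negligible. By \eqref{multi}, the terms with $x_i\ne1$ for some $i\ge2$ contribute $\lle y^{-c_t}$. Lemma \ref{lem:mean} evaluates the remaining terms.
\end{proof}

Let $H$ be large in terms of $\delta$, and put
\[
\alpha=10^{-5},\qquad\theta=\frac{c_0}{2H},\qquad\theta_1=H^{-20\alpha},\qquad D=\lceil H^{5\alpha}\rceil,\qquad n=2\lceil H^{2\alpha}\rceil .
\]
The pair $(\theta,\theta_1)$ is admissible, and $H^{0.9}\le e^v\le H$. For $k\ne1$, Lemmas \ref{lem:ind} and \ref{lem:model} give
\begin{equation}\label{triv}
|\langle S_2^{(k)},S_2\rangle|\le\cB^{-2}\|A_3MB^{(k)}\|\,\|A_3MB^{(1/k)}\|\ll1 .
\end{equation}

\emph{Step 1: trimming the resonator.} There is a polynomial $\xi$ in $z,\bar z$, of degree at most $D$, such that for a complex Gaussian $z$ of variance $v$,
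\begin{equation}\label{xi}
\bE|\xi-e^{-v/2}G|^2\ll H^{-1/150},\qquad(\bE|\xi|^{4n})^{1/2n}\ll H^{1.2}.
\end{equation}
Indeed, let $\varphi_1$ be a smooth cutoff supported in $[-2,1.1]$ and equal to $1$ on $[-1,1.09]$. We have $\bE|e^z-G|^2\le e^{2v/3}$. Under the probability density $e^{-v}|e^z|^2$, the variable $\Re z$ is normal with mean $v$ and variance $v/2$. Hence $e^{z-v/2}\varphi_1(\Re z/v)$ satisfies \eqref{xi}. This function is an integral of $e^{i(t\Re z+\Im z)}$ against a function of $t$ that is $\ll_jH^2(1+|t|)^{-j}$. Restrict to $|t|\le H^\alpha$, and replace the exponential by its first $D$ Taylor terms. The error in $L^{4n}$ is
\[
\ll H^{-1}+H^2(4e^2nvH^{2\alpha}/D)^{D/2}\ll H^{-1}.
\]

Put $R=e^{v/2}\cB^{-1}w\,\ov{A_3B_1}M$ and $S=\bar\xi R$, so that $S_2=e^{-v/2}\ov GR$. By Lemmas \ref{lem:mean} and \ref{lem:model}, $\|R\|^2\ll\theta_1^{-2}=H^{40\alpha}$. Let $\xi_1,\xi_2$ be polynomials in $z,\bar z$ of degree at most $D$. Arguing as for \eqref{triv}, for $k\ne1$,
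\[
|\langle(\xi_1R)^{(k)},\xi_2R\rangle|\le\|R\|^2[\xi_1]_2[\xi_2]_2+o(1).
\]
It follows that for $k\neq 1$,
\begin{equation}\label{trim}
\langle S^{(k)},S\rangle-\langle S_2^{(k)},S_2\rangle\ll H^{-1/400},\qquad\text{and}\qquad\|\Pi(S_2-S)\|^2\ll H^{-1/400}.
\end{equation}
For the second bound we averaged over arbitrarily many conjugates.

\emph{Step 2: a positive definite kernel.} Let $\mathcal P$ be the set of primes of $\Gamma$ in $(H^{0.99\alpha},H^\alpha]$, with probabilities proportional to $1/\ell$. Let $a$ and $b$ be independent products of $1/\alpha$ independent elements of $\mathcal P$, and let $\nu$ be the law of $b/a$. Then $\nu$ is positive definite, and
\[
\nu(1)\ge H^{-1},\qquad\sum_k\nu(k)^2\le H^{-1.9},\qquad\nu([\thalf,2])\ll1/\log H .
\]
Let $\nu_0(k)=\nu(k)$ if $\nu(k)\le H^{-1.4}$, and $\nu_0(k)=0$ otherwise. Then $\nu_0(1)=0$, and $\nu-\nu_0$ has mass at most $H^{-1/2}$.

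Let $\cF=\{\prod_{\ell\in\mathcal P}\ell^{e_\ell}:0\le e_\ell<100/\alpha\}$, so that $2\log|\cF|\le n$. The symmetric matrix $K=(\nu_0(k/k'))_{k,k'\in\cF}$ has all eigenvalues $\ge-H^{-1/2}$, and its entries sum to at least $0.9|\cF|$. Write $K=K_1+K_2$, where $K_1$ is the spectral part with eigenvalues $>H^{-1/2}$. Since $0\le K_1\le H^{1/2}K^2$, the entries of $K_1$ are at most $H^{-1.4}$ in size. So the columns $\kappa_k$ of $K_2$ satisfy
\begin{equation}\label{K2}
\|K_2\|_{\rm op}\le H^{-1/2},\qquad\|\kappa_k\|_2^2\le H^{-1.9},\qquad\|\kappa_k\|_\infty\le2H^{-1.4}.
\end{equation}

For a matrix $K'$ put $\cQ(K')=|\cF|^{-1}\sum K'_{kk'}\langle S^{(k)},S^{(k')}\rangle$. Write $S=\Pi S+(S-\Pi S)$. As $K_1\ge0$ and its entries sum to at least $|\cF|/2$,
\begin{equation}\label{pos}
\thalf\|\Pi S\|^2\le\cQ(K_1)=\cQ(K)-\cQ(K_2).
\end{equation}
By \eqref{dual}, \eqref{triv} and \eqref{trim}, $\cQ(K)\ll1/\log H$.

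\emph{Step 3: the remainder.} Let $X$ be the Hermitian matrix with entries $\ov{\xi^{(k)}}(K_2)_{kk'}\xi^{(k')}$, and put $\beta=H^{-1/20}$. Since $\|X\|_{\rm op}\le\beta+\beta^{1-n}\tr X^n$,
\[
|\cQ(K_2)|\le\beta\|R\|^2+\beta^{1-n}\max_{k\in\cF}\E|R^{(k)}|^2\tr X^n .
\]
Each term of the last average involves at most $n+1$ conjugates. Lemma \ref{lem:ind} applies with $Q_0=y_1^{2nD}$, because $n^5D\theta_1\ll H^{-5\alpha}$. So we may replace the conjugates by independent copies of the random model. There $\bE|R|^4\le H^{O(1)}$, by Lemma \ref{lem:model}. By Cauchy's inequality,
\begin{equation}\label{QK2}
|\cQ(K_2)|\ll H^{-1/25}+H^{O(1)}\beta^{-n}|\cF|\,(\bE\|X\|_{\rm op}^{2n})^{1/2},
\end{equation}
where the $\xi^{(k)}$ are now independent copies $\xi_k$ of the variable in \eqref{xi}.

For independent positive semidefinite matrices $Y_k$ of dimension at most $e^{n/2}$, the matrix Rosenthal inequality \cite[Theorem A.1]{CGT} states that
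\[
\Big(\bE\Big\|\sum Y_k\Big\|_{\rm op}^n\Big)^{1/n}\ll\Big\|\sum\bE Y_k\Big\|_{\rm op}+n\big(\bE\max\|Y_k\|_{\rm op}^n\big)^{1/n}.
\]
So for fixed vectors $u_k$, the $L^n$ norm of $\|\sum|\xi_k|^2u_ku_k^*\|_{\rm op}$ is
\begin{equation}\label{ros}
\ll\Big\|\sum u_ku_k^*\Big\|_{\rm op}+nH^{1.2}\max\|u_k\|_2^2 .
\end{equation}

For $I\subset\cF$ let $\Xi_I$ be the diagonal matrix with entries $\xi_k1_{k\in I}$. The off-diagonal part of $X$ is four times the average of $\Xi_I^*K_2\Xi_{\cF\setminus I}$ over all $I$. By \eqref{K2} and \eqref{ros}, in $L^n$ norm,
\[
\|\Xi_I^*K_2\|_{\rm op}^2\ll nH^{-0.7},\qquad\max_k\|\Xi_I^*\kappa_k\|_2^2\ll nH^{-1.6}.
\]
The maximum costs only $|\cF|^{1/n}\ll1$. Now condition on $\Xi_I$, and apply \eqref{ros} with $u_k=\Xi_I^*\kappa_k$ for $k\notin I$. This gives $\|\Xi_I^*K_2\Xi_{\cF\setminus I}\|_{\rm op}^2\ll n^2H^{-0.4}$ in $L^n$ norm. The diagonal of $X$ has norm $\ll H^{-0.2}$ in $L^{2n}$.

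Hence $\bE\|X\|_{\rm op}^{2n}\le H^{-n/5}$, and \eqref{QK2} gives $\cQ(K_2)\ll H^{-1/25}$. By \eqref{pos} and \eqref{trim}, $\|\Pi S_2\|^2\ll1/\log H$. Taking $H$ large finishes this case.

\subsection{The case where some $g_\ell$ is positive}

Fix a large $J$. There are primes $\ell_1<\dots<\ell_J$ in $\Gamma$ with $\ell_{i+1}>2\ell_i$ and $g_{\ell_i}\le c_0/4\ell_J$. Otherwise, for every large $H$, one of the intervals $[4^iH,\frac324^iH]$ with $1\le i\le J$ would contribute $\gg_J1/\log H$ to $\sum g_\ell$. Summing over $H=4^{Jm}$ would contradict $\sum g_\ell\le1$. Take $\theta=\theta_1=\min(\delta^2,c_0/4\ell_J)$, so that $B=B_1$.

Fix $\ell$ with $g_\ell>0$. Let $\ell^e$ be the largest power of $\ell$ that divides $p_0-1$ for some prime $p_0\mid q$. Since $\ell^{e\omega(q)}\ge q^{g_\ell+o(1)}$, both $e$ and $p_0$ tend to infinity. Fix a large power $D$ of $\ell$. Let $\tau_u\in\mathcal G$ have component $1+u\ell^e/D$ at $\ell$ and $1$ elsewhere. This defines an action of $u\in\mz/D\mz$. We have $x^{\tau_u}=x\pi(x)^u$, where $\pi$ is a homomorphism with $\pi^D=1$, whose image modulo $p_0$ has order $D$.

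Let $S$ be the average of the $S_2^{\tau_u}$. By \eqref{dual}, the $S^{(\ell_i)}$ are asymptotically orthogonal, so $\|\Pi S_2\|^2\le\|S\|^2/J+o(1)$. It remains to show that $\|S\|\ll1$ when $D$ is large in terms of $\theta$.

As in \eqref{triv}, $\|S\|^2$ is at most the average over $u$ of
\[
\cB^{-2}\E|A_3M|^2|B^{\tau_u}|^2=\cB^{-2}\sum_{x,x'}c(x')b(x)\E\chi(xx'\pi(x)^u),
\]
where $c$ and $b$ are the coefficients of $|A_3M|^2$ and $|B|^2$. The terms with $x=1$ give $\cB^{-1}[A_3M]_2^2+o(1)\ll1$. In the others we may assume $h(x')\le q^{\delta}$ by \eqref{tail}, and then $d\ge q^{1/2}$ in \eqref{orth}.

Suppose $r=xx'\ne1$. Then $r^D\equiv1\bmod d$. There are $\lle1$ such $r$, and each contributes $\lle h(r)^{-1/2}\le d^{-1/2D}$.

Suppose $xx'=1$. Then $|\E\chi(\pi(x)^u)|\le1/(p_0-2)$, unless $x$ lies in a subgroup $\mathcal H$ of $(\mz/p_0\mz)^*$ of index $I=D/(u,D)$. The $\ell^2$ norms of $b$ and $c$ are $O_\theta(1)$ by Lemma \ref{lem:model}. So it suffices to show that $\sum_{1\ne x\in\mathcal H}|b(x)|^2$ is small when $I$ is large.

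Here $b(x)\ll_\theta h(x)^{-1/2}$, and $x$ has $O_\theta(1)$ prime factors, all in $(y,q]$. Fixing all but one of them bounds the sum by $O_\theta(\Sigma)$, where $\Sigma$ is the largest sum of $1/p$ over the primes of $(y,q]$ in one coset of $\mathcal H$. Let $j=\lceil2/\theta\rceil$. Products of $j$ such primes lie in one coset, belong to $[q^2,q^j]$, and have no prime factor up to $y$. The upper bound sieve gives $\Sigma^j\ll_\theta1/I$. The mean of $I^{-1/2j}$ over $u$ tends to $0$ as $D\to\infty$, which completes the proof. \qed

\section{Proof of Proposition \ref{prop:S3}}

It is enough to prove that $\E|S_3|\ll\sqrt\eta$. Choose $m$ with $2^{-m}\le\eta$, and let $s_j=\Lambda^j$ for $1\le j\le m$, where $\Lambda$ is large in terms of $\eta$. Put $Y_0=q^\delta$, $Y_j=q^{\delta e^{s_j}}$, $Y=Y_m$, and
\[
\Sigma_j(t)=\Re\sum_{Y_0<p\le Y_j}\frac{\lambda(p)\chi(p)}{p^{1/2+it/\log Y_0}} .
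\]
Let $\boldsymbol\Sigma$ be the vector of all $\Sigma_j(t)$ with $t\in e^{-s_j}\mz$ and $|t|\le1/\eta$. Let $\Psi_0$ be a continuous function of $\boldsymbol\Sigma$, with values in $[0,1]$. We take it to be $1$ if all entries satisfy $\Sigma_j(t)\le s_j$, and $0$ if some entry satisfies $\Sigma_j(t)\ge s_j+1$.

In the random model, $\Sigma_j(t)$ is asymptotically normal with mean $0$ and variance $s_j/2+O(1)$. By the union bound, for large $\Lambda$,
\[
\bE(1-\Psi_0)^2\ll\eta^{-1}\sum_js_j^{-1/2}\le\eta .
\]

Let $\bE_t$ be expectation with density proportional to $|P_{Y_0,Y}(it/\log Y_0)|^2$. Under it the $\chi(p)$ remain independent. If $|t|\le1/\eta$, choose grid points $t_j$ with $|t-t_j|\le e^{-s_j}$. By \eqref{RS} and the central limit theorem, the $\Sigma_j(t_j)$ are asymptotically jointly normal under $\bE_t$. Their means are $s_j+O(1)$, their variances are $s_j/2+O(1)$, and their correlations are $O(\Lambda^{-1/2})$. So for large $\Lambda$,
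\[
\bE_t\Psi_0^2\le2^{-m}+\eta+o(1)\qquad(|t|\le1/\eta).
\]

By Bernstein's weighted approximation theorem, for any $\eta'>0$ there is a real polynomial $\Psi$ in $\boldsymbol\Sigma$ with $|\Psi-\Psi_0|\le\eta'\exp\|\boldsymbol\Sigma\|_1$. The exponential moments of $\boldsymbol\Sigma$ under $\bE$ and $\bE_t$ are bounded in terms of $\eta$. So we can choose $\Psi$, of degree independent of $\delta$, such that
\begin{equation}\label{Psi}
[1-\Psi]_2^2\ll\eta,\qquad\int\frac{\bE_t\Psi^2}{1+t^2}\,dt\ll\eta .
\end{equation}

Let $i\in\{1,2\}$, and put
\[
T(u)=M\Psi\sum_{p\mid n\Rightarrow p\le Y}\frac{\lambda(n)\chi(n)}{\sqrt n}W_i\Big(\frac{u+\log n}{\log q}\Big).
\]
By independence, $[A_iM\Psi]_2^2=\sum|\lambda(n)|^2n^{-1}[T(\log n)]_2^2$, summed over $n$ with no prime factor up to $Y$. By Shiu's theorem \cite{Shiu} and \eqref{RS}, the sum of $|\lambda(n)|^2/n$ over such $n>1$ in any interval $(x,ex]$ is $\ll1/\log Y$. Sobolev's inequality gives
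\[
[A_iM\Psi]_2^2\ll[T(0)]_2^2+\frac1{\log Y}\int\big([T(u)]_2^2+[T'(u)]_2^2\big)\,du .
\]

At frequency $t/\log Y_0$, the Fourier transform of $W_i(u/\log q)$ is $\ll_j(1+|t|)^{-j}\log Y_0$. By Lemma \ref{lem:model},
\[
[P_{1,Y}(it/\log Y_0)M\Psi]_2^2\ll(2+|t|)^{O(1)}\frac{\log Y}{\log y}\,\bE_t\Psi^2 .
\]
So by Plancherel's theorem and \eqref{Psi}, the integral term is $\ll\eta\delta/\theta$. In $T(0)$ only $n\ge q^{1/3}$ occur. Mellin inversion on the line $\Re s=-1/\log Y$ therefore gives
\[
[T(0)]_2^2\ll_\eta(\delta/\theta)\exp\big(-1/(3\delta e^{s_m})\big).
\]
For small $\delta$ we conclude that $[A_iM\Psi]_2^2\ll\eta\cB$. The same argument with $1$ in place of $\Psi$ gives $[A_iM]_2^2\ll\cB$.

For small $\delta$, the polynomial $|M\Psi|^2$ has height $\le q^{1/500}$, so Lemma \ref{lem:mean} transfers these bounds to characters. Since $B$ and $\Psi$ involve disjoint sets of primes,
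\[
\E|A_iMB|\le\|A_iM\Psi\|\,\|B\|+\|A_iM\|\,\|B(1-\Psi)\|\ll\sqrt\eta\,\cB.\qed
\]

\section{Proof of Proposition \ref{prop:bil}}\label{sec:bil}

The notation of this section is independent of the preceding ones. Put $r=\lceil32/\delta^2\rceil$. Implied constants may depend on $a$, $b$ and $\delta$.

\subsection{Reduction to traces}

Define a matrix indexed by $(\mz/q\mz)^*$ by
\[
U(y,x)=\frac1{q^2\phi(q)}\sum_{\chi\text{ primitive}}\chi(u)\,\tau(\chi^b\psi_1)^2\,\ov{\tau(\chi^a\psi_2)}^2\,\ov\chi(y)^b\chi(x)^a .
\]
We must bound $\Theta=|\sum\alpha_y\beta_xU(y,x)|$ for unit vectors $\alpha,\beta$ supported in $[1,q^{1-\delta}]$.

We have $U(t^ay,t^bx)=U(y,x)$. For each prime $t\le T=q^{\delta/2b}$ with $t\nmid q$, the dilates $\alpha_{y/t^a}$ and $\beta_{x/t^b}$ thus give the same value $\Theta$. They are supported in $[1,q^{1-\delta/2}]$. An integer below $q$ has $O(\log q)$ prime factors, so the matrix whose columns are the dilates of $\alpha$ has operator norm $\lle1$, and likewise for $\beta$.

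Let $D_j$ be multiplication by $e(jx/q)$, and $J=q^{\delta/2}/10$. A Fej\'er kernel gives $W=\sum_{|j|\le J}\omega_jD_j$ with $0\le\omega_j\ll1/J$, such that $W\ge0$ everywhere and $W\ge1$ on $[1,q^{1-\delta/2}]$. The $\ell^{2r}$ norm of the diagonal of a matrix is at most its Schatten $2r$-norm. Therefore
\begin{equation}\label{amp}
T\Theta^{2r}\lle\tr(WU^*WU)^r\ll J^{-2r}\sum_{|h_i|,|j_i|\le J}\Big|\tr\prod_{i=1}^rD_{h_i}U^*D_{j_i}U\Big| .
\end{equation}
We shall show that the right side is $\lle1$. The proposition then follows with $c(\delta)=\delta/5r$.

By the Chinese remainder theorem, the last trace is a product of traces $T_p$ of the same form modulo the primes $p\mid q$. In $T_p$ the unit $u$ is changed, and all $h_i,j_i$ are multiplied by a common unit. The local matrix $U$ has operator norm at most $b$, so $T_p\ll p$.

Read indices modulo $r$. Over an algebraically closed field, call $i$ \emph{good} if $h_i\ne0$ and $\sum_{l\in I}\zeta_lj_l\ne0$ whenever the $\zeta_l$ are $b$th roots of unity and
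\[
I=\{i,\dots,i+m-1\}\quad\text{or}\quad I=\{i-m,\dots,i-1\},\qquad1\le m<r .
\]

\begin{mylemma}\label{lem:trace}
If two consecutive indices are good over $\ov{\mathbb F}_p$, then $T_p\ll1$.
\end{mylemma}

Assume this, and let $p$ be large. If its hypothesis fails, at least $r/2$ indices are not good. Then either $r/4$ of the $h_i$ vanish, or $r/4$ indices $i$ have a vanishing form $\sum_{l\in I}\zeta_lj_l$.

In the second case, lift the matrix $C$ of these forms to $\mc$. The entrywise product of $C$ and $\ov C$ has the indicators of the sets $I$ as rows. Their cyclic differences are the edge vectors of a graph without loops that covers at least $r/4$ vertices. So this product has rank at least $r/8$, and $C$ has rank at least $\sqrt{r/8}$. There are finitely many such matrices, so the same holds modulo large $p$.

Thus $T_p\ll1$ outside $O(1)$ linear subspaces of codimension at least $\sqrt{r/8}\ge2/\delta$. Fix $d\mid q$, and one such subspace for each $p\mid d$. Putting the equations in echelon form, the $l$th of the $2r$ variables is determined by the earlier ones modulo some $d_l\mid d$, where $\prod d_l\ge d^{2/\delta}$. The proportion of such tuples in \eqref{amp} is
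\[
\ll\prod_l(d_l^{-1}+J^{-1})\ll\prod_ld_l^{-\delta/2}\le d^{-1}.
\]
If $d$ is the product of the exceptional primes of a tuple, its trace is $\lle d$. There are $\lle1$ choices of $d$ and the subspaces, so \eqref{amp} is $\lle1$.

\subsection{A vanishing criterion}

The exponential sum $T_p$ is degenerate with respect to its Newton polyhedron, so we treat one variable at a time. The hypothesis below is a partial form of Broughton's tameness condition \cite{Br}. The passage from characteristic zero follows the method of Katz \cite{Ka1}.

Given $p$, choose a prime $\ell\equiv1\bmod(p-1)$ that is a primitive root modulo $p$. Let $\mathcal K$ be the Kummer $\mq_\ell$-sheaf on $\Gm^d$ attached to any character of $(\mathbb F_p^*)^d$, and write $\mathcal L(\Phi)$ for an Artin--Schreier sheaf. \emph{Semiperverse} means lying in ${}^pD^{\le0}$, as in \cite{BBD}. Put $\vartheta_i=z_i\partial/\partial z_i$.

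\begin{mylemma}\label{lem:geom}
Let $S$ be of finite type over $\mz$, and let $\Phi$ be a function on $\Gm^d\times S$. Suppose that for each $s\in S(\mc)$, the coordinate $z_1$ is bounded on the set where all $|\vartheta_i\Phi_s|\le1$. Let $p$ be large in terms of $S$ and $\Phi$, let $s\in S(\ov{\mathbb F}_p)$, and put $\mathcal M_\gamma=\mathcal K\otimes\mathcal L(\gamma\Phi_s)$. If $Rz_{1!}\mathcal M_\gamma[d]$ is semiperverse for all $\gamma\ne0$, then $H_c^i(\Gm^d,\mathcal M_\gamma)=0$ for all $i>d$ and $\gamma\ne0$.
\end{mylemma}

\begin{proof}
\emph{Step 1.} Let $s\in S(\mc)$ and $u_0\in\mc$, and let $x_0$ be transcendental over $\mq(s,u_0)$. We claim that on $\{z_1=x_0\}$, the map $\Phi_s$ is a trivial fibration over a disc about $u_0$.

The invariant metric on the torus is complete. So, using the gradient flow, it suffices to show that $(u_0,0,\dots,0)$ is not a limit of values of $(\Phi_s,\vartheta_2\Phi_s,\dots,\vartheta_d\Phi_s)$. If it were, it would be the value at $t=0$ along an arc $z\in\Gm^d(\mc((t)))$ with $z_1=x_0$. Take a derivation $\partial$ of $\mc$ over $\mq(s,u_0)$ with $\partial x_0=x_0$, and let it act on coefficients. Then $\partial z_i/z_i\in\mc[[t]]$, and
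\[
\partial(\Phi_s(z))=\vartheta_1\Phi_s(z)+\sum_{i\ge2}\vartheta_i\Phi_s(z)\,\partial z_i/z_i .
\]
Hence $\vartheta_1\Phi_s(z)$ also vanishes at $t=0$. The closure of the image of $(z_1,\vartheta_1\Phi_s,\dots,\vartheta_d\Phi_s)$ is a variety defined over $\mq(s)$. It contains $(x_0,0)$, so it contains $\mc\times\{0\}$. This contradicts the hypothesis.

\emph{Step 2.} Consider the sheaves $\mathcal R^i=R^i(\Phi_s,z_1)_!\mathcal K$ on $\mathbb A^1\times\Gm$, with coordinates $(u,x)$. We claim that for large $p$ they are lisse at the generic point of every line $u=u_0$.

By Noetherian induction we may take $S$ integral, regular and of generic characteristic zero, and may replace it by a finite \'etale cover of a dense open set. Over any such base, the compactly supported direct images of all Kummer sheaves are lisse on one dense open set, independent of the sheaf and of $\ell$. This follows by stratifying the generic fibre, resolving singularities, and using that Kummer sheaves are tame \cite[Section 4.7]{Ka1}.

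So the $\mathcal R^i$, formed over $\mathbb A^1\times\Gm\times S$, are lisse on the complement $V$ of a hypersurface $P(u,x)\prod_j(u-u_j)=0$. Here the $u_j$ are disjoint sections over $S$, and $P$ does not vanish identically on any line $u=u_0$ in any fibre. Likewise, their restrictions are lisse on an open part $V_j$ of $\{u=u_j,\ P\ne0\}$ that meets every fibre.

By Step 1, $\mathcal R^i$ is lisse at the generic point of $V_j$. By purity of the branch locus, $\mathcal R^i|_V$ extends to a lisse sheaf on $V\cup V_j$. On $V_j$, the natural map from $\mathcal R^i$ to this extension is a map of lisse sheaves which is generically an isomorphism. It is therefore an isomorphism, and the claim follows.

\emph{Step 3.} Let $C=R(\Phi_s,z_1)_!\mathcal K[d]$, and let $\pi$ be the projection to the $u$-line. By hypothesis, the Fourier transform of $C$ in $u$ is semiperverse on $\gamma\ne0$. The Fourier transform is $t$-exact \cite{La}. So for $i>0$ the sheaf ${}^p\mathcal H^i(C)$ is pulled back from the $x$-line, and its image under $R\pi_!$ is constant.

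Next, $R\pi_!\,{}^p\tau_{\le0}C$ lies in perverse degrees $\le1$. The shifted pullback of its degree $1$ part is a quotient of ${}^p\mathcal H^0(C)$, by \cite[4.2.6.2]{BBD}. By Step 2, this part is lisse. Hence the perverse cohomology sheaves of $R\Phi_{s!}\mathcal K[d]$ are lisse in all positive degrees.

The ranks of the sheaves $R^i\Phi_{s!}\mathcal K$ are bounded independently of $p$ and $\mathcal K$, by \cite[Theorem 12]{Ka2}. By our choice of $\ell$, the group $\mathrm{GL}_n(\mq_\ell)$ has no element of order $p$ when $n<p-1$. So all the perverse cohomology sheaves are tame, and those in positive degrees are constant. After tensoring with $\mathcal L(\gamma u)$, a tame perverse sheaf on $\mathbb A^1$ has no compactly supported cohomology in positive degrees, and a constant one has none at all.
\end{proof}

\subsection{Proof of Lemma \ref{lem:trace}}

We may assume that $p$ is large and that $1$ and $2$ are good. Including the trivial character changes $U$ by a matrix of rank one and norm at most $1$, and so changes $T_p$ by $O(1)$. Open the Gauss sums and use $(a,b)=1$. After rescaling $x$ and $y$, which preserves goodness, and removing diagonal unitary factors, which cancel in the trace, the matrix becomes
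\[
p^{-2}\sum_{\rho,s,t\in\mathbb F_p^*}\psi_1^a\ov\psi_2^{\,b}(\rho)\,e\Big(\frac{s+x\rho^b/s+t+y\rho^a/t}p\Big).
\]

Form a cycle with vertices $x_1,y_1,\dots,x_r,y_r$ and edges $e_i=\{x_i,y_i\}$, $e_i'=\{y_i,x_{i+1}\}$. Give each edge $e=\{x_e,y_e\}$ three variables $\rho_e,s_e,t_e$, and put $s_e'=x_e\rho_e^b/s_e$, $t_e'=y_e\rho_e^a/t_e$. Then $p^{4r}T_p$ is an exponential sum over $\Gm^{8r}$, twisted by a multiplicative character, with phase
\[
\Phi=\sum_i(h_ix_i+j_iy_i)+\sum_e(s_e+s_e'+t_e+t_e').
\]
By Deligne's theorem \cite{De} and the bound for Betti numbers in \cite[Theorem 12]{Ka2}, it suffices to prove that $H^i_c=0$ for $i>8r$. Let $S\subset\mathbb A^{2r}_{\mz}$ be the open set of $(h_i,j_i)$ where $1$ and $2$ are good.

\emph{Boundedness.} Fix a point of $S(\mc)$, and suppose that all logarithmic derivatives of $\Phi$ are $O(1)$. Put $\xi_e=bs_e'$ on the edges $e_i$, and $\xi_e=-bs_e'$ on the edges $e_i'$. The edge variables show that $s_e-s_e'$, $t_e-t_e'$ and $bs_e'+at_e'$ are $O(1)$. So when $|\xi_e|$ is large,
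\begin{equation}\label{edge}
x_e^a=a^{2b}b^{-2a}\,y_e^b\,\xi_e^{2a-2b}\big(1+O(|\xi_e|^{-1})\big).
\end{equation}
The vertex variables give
\begin{equation}\label{vertex}
\xi_{e_i}=\xi_{e'_{i-1}}-bh_ix_i+O(1),\qquad\xi_{e_i'}=\xi_{e_i}-aj_iy_i+O(1).
\end{equation}

Suppose that $x_1\to\infty$ along a sequence. Reversing the cycle if necessary, assume $|\xi_{e_1}|\ge|\xi_{e_r'}|$. Then $|\xi_{e_1}|\gg|x_1|$, and \eqref{edge} with $b>2a$ gives $\xi_{e_1}=o(|y_1|)$. We claim that for $1\le l\le r$ there are $b$th roots of unity $\zeta_l$ with
\begin{equation}\label{walk}
y_l=\zeta_ly_1+O(1),\qquad\xi_{e_l'}=\xi_{e_1}-a(\zeta_1j_1+\dots+\zeta_lj_l)y_1+O(1).
\end{equation}
This is clear for $l=1$. If it holds for some $l<r$, then $|\xi_{e_l'}|\asymp|y_1|$, because $1$ is good. By \eqref{edge}, $|x_{l+1}|^a\asymp|y_1|^{2a-b}\to0$. So $\xi_{e_{l+1}}=\xi_{e_l'}+O(1)$, and \eqref{edge} gives $y_{l+1}^b=y_l^b(1+O(|y_1|^{-1}))$. This proves \eqref{walk} for $l+1$.

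Take $l=r$. If $\sum\zeta_lj_l\ne0$, then $|\xi_{e_r'}|\asymp|y_1|$, contrary to $|\xi_{e_1}|\ge|\xi_{e_r'}|$. Otherwise $\xi_{e_r'}=\xi_{e_1}+O(1)$, contrary to \eqref{vertex}. So $x_1$ is bounded.

Similarly, if $x_1\ne0$ is held fixed and its derivative is ignored, then $x_2$ is bounded. For otherwise the same walk, started at the good index $2$, would reach $x_1$ and show that $x_1\to0$.

\emph{Semiperversity.} Work over $\ov{\mathbb F}_p$, and fix $x_1$. The vertices $x_1,x_2$ cut the cycle into a short arc, through $y_1$, and a long arc. By the K\"unneth formula, the direct image of $\mathcal M_\gamma$ on the $x_2$-line is $C_1\otimes C_2$, up to a lisse twist, with one factor for each arc.

The complex $C_2[8r-8]$ is perverse. Indeed it arises from the punctual sheaf at $x_1$ by a succession of $t$-exact operations on $\Gm$. These are inversion, pullback and pushforward by power maps, twists by lisse sheaves, and $!$-convolution with a shifted Artin--Schreier sheaf. The last is a Fourier transform, and occurs four times for each of the $2r-2$ edges.

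A stalk of $C_1$ is the cohomology of $\Gm^7$ with a phase having nine monomials, namely $y_1$ and $s_e,s_e',t_e,t_e'$ for two edges $e$. Written additively, the relations among their exponents are spanned by
\[
a(s_e+s_e')=b(t_e+t_e'-y_1).
\]
A face of the Newton polyhedron not containing $0$ is cut out by $L=1$, where $L$ is a linear form with $L\le1$ on all nine exponents. If the exponents on this face were dependent, they would include $s_e,s_e',t_e,t_e'$ for some $e$. Then $2a=b(2-L(y_1))\ge b$, which is false. So the exponents on each such face are independent, and the phase is non-degenerate for large $p$. For a non-degenerate phase with a Newton polyhedron of full dimension, and any Kummer twist, the cohomology lies in the middle degree \cite[Theorem 0.1]{Fu}. So $C_1$ is a sheaf placed in degree $7$, and $(C_1\otimes C_2)[8r-1]$ is semiperverse.

\emph{Conclusion.} Apply Lemma \ref{lem:geom} over $S\times\Gm$, with $x_1$ as a parameter and $z_1=x_2$. It shows that every fibre of $x_1$ has no cohomology above degree $8r-1$. In particular $Rx_{1!}\mathcal M_\gamma[8r]$ is semiperverse. A second application of Lemma \ref{lem:geom}, over $S$ and with $z_1=x_1$, gives $H^i_c=0$ for $i>8r$. \qed

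\begin{myremark}
The main use of the assumption that $q$ is squarefree is in Lemma \ref{lem:trace}. Modulo $p^3$ and higher powers, the traces can be large whenever $\Phi$ has a degenerate critical point. This is a condition of codimension one, which is not rare enough in the short boxes of \eqref{amp}. The corresponding theorem for all integers $q$ is therefore not proved here.
\end{myremark}

\end{document}
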